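\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\uh}{\widehat{u}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{\textbf{Propagating terraces in periodic media of arbitrary dimension: existence and convergence}}
\author{Claude}
\date{Autonomous unpublished manuscript}
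\maketitle

\begin{abstract}
We study spatially periodic reaction-diffusion equations in $\R^N$ with an arbitrary $C^1$ nonlinearity. We assume only that a periodic steady state invades the zero state in a given direction. We prove that there is a unique minimal propagating terrace in this direction, made of finitely many pulsating fronts, and that every solution with front-like initial data converges to it uniformly in space, up to shifts of the fronts. The steady states may be degenerate, unordered and infinite in number, and several fronts may have the same speed. For Heaviside data on the line this is a theorem of Ducrot, Giletti and Matano, whose proof counts intersections. In place of that argument we use a principle valid in all dimensions: an entire solution that increases under all large translations in a space-time cone also increases under the small ones.

\vspace{0.2in}\noindent\textbf{Key words}. Propagating terrace, pulsating front, periodic medium, degenerate nonlinearity, Liouville theorem.

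\vspace{0.1in}\noindent\textbf{2020 Mathematics Subject Classification}. 35K57, 35C07, 35B08, 35B40, 35B53.
\end{abstract}

\section{Introduction}

This paper describes the large time behavior of solutions of
\begin{equation}\tag{$E$}\label{E}
\partial_t u=\dv(A(x)\nabla u)+f(x,u),\qquad t>0,\ x\in\R^N,
\end{equation}
in any dimension $N\ge1$. The matrix field $A$ is symmetric, positive definite and of class $C^{1,\alpha}$. The function $f\in C^1(\R^N\times\R)$ satisfies $f(x,0)\equiv0$. Both are periodic in $x$, which always means $\Z^N$-periodic. We are given a positive periodic stationary solution $p$, and all solutions considered below lie between $0$ and $p$. By a \textbf{steady state} we mean a periodic stationary solution in this range.

Fix a unit vector $e$, rational or not. Our only hypothesis on the dynamics is that $p$ invades $0$ in the direction $e$.

\begin{assumption}\label{ass}
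For some $\eta\in(0,\min p)$, the solution of \eqref{E} with initial datum $(p-\eta)\mathbf 1_{\{x\cdot e\le0\}}$ tends to $p$ locally uniformly as $t\to+\infty$.
\end{assumption}

This holds in every direction as soon as one solution with a continuous, compactly supported datum $u_0<p$ tends to $p$ locally uniformly, which is the hypothesis of Ducrot, Giletti and Matano \cite{DGM}. It covers the usual monostable and combustion equations, as well as bistable and multistable ones when propagation is not blocked. It puts no restriction on the number, the ordering or the linear stability of the steady states.

We call a measurable initial datum $0\le u_0\le p$ \textbf{front-like} if, for some $R>0$,
\begin{equation}\label{frontlike}
u_0\ge p-\eta\ \text{ on }\{x\cdot e\le-R\},\qquad u_0=0\ \text{ on }\{x\cdot e\ge R\}.
\end{equation}
The Heaviside type data $p\,\mathbf 1_{\{x\cdot e\le a\}}$ are the basic example.

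The equation is invariant under the group $G=\R\times\Z^N$. For $\gamma=(\tau,k)\in G$ and $a\in\R$ we write
\[
v^\gamma(t,x)=v(t+\tau,x+k),\qquad v^a(t,x)=v(t+a,x),
\]
and we call $v^a$ a time shift of $v$. An \textbf{entire solution} is one defined on $\R\times\R^N$. For a solution $u$ of the Cauchy problem, $\Omega(u)$ is the set of locally uniform limits of $u^{(t_n,k_n)}$ with $t_n\to+\infty$ and $k_n\in\Z^N$. By parabolic estimates it is a compact, $G$-invariant set of entire solutions. Its elements are the \textbf{limit orbits} of $u$.

\begin{definition}[Pulsating front]\label{def:front}
A \textbf{front} of speed $c>0$ is an entire solution $U$ such that $U^\gamma=U$ for all $\gamma$ in
\[
\Gamma_c=\{(\tau,k)\in G:\ k\cdot e=c\tau\},
\]
and such that $U(t,\cdot)$ converges locally uniformly, as $t\to\pm\infty$, to steady states $U(\pm\infty)$ with $U(-\infty)<U<U(+\infty)$. It is \textbf{increasing} if $\partial_tU>0$.
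\end{definition}

Thus $U(t,x)=\widetilde U(s,x)$, where $s=t-x\cdot e/c$ is the \textbf{phase}. The profile $\widetilde U$ is periodic in $x$ and tends uniformly to $U(\pm\infty)$ as $s\to\pm\infty$.

In dimension $N\ge2$, fronts have been constructed by different methods for combustion and monostable equations \cite{BH02,We} and for bistable ones \cite{Du,GR1}. Much less is known about convergence to them. For KPP equations, Hamel and Roques \cite{HR} treat data with the same tail as a front, and Shabani \cite{Sh} obtains the logarithmic delay for localized data. For combustion and bistable equations, Guo, Hamel and Rossi \cite{GHR} show that front profiles appear along some sequences of times and points, for data with general supports.

\subsection{Terraces in a given direction}

When there are steady states between $0$ and $p$, the invasion may take place in several stages. Fife and McLeod \cite{FM} found this for homogeneous equations. The following notion was introduced in \cite{DGM} for $N=1$.

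\begin{definition}\label{def:terrace}
A \textbf{propagating terrace} consists of steady states $p=p_0>p_1>\dots>p_J=0$ and of fronts $U_1,\dots,U_J$, with $U_i(+\infty)=p_{i-1}$ and $U_i(-\infty)=p_i$, whose speeds satisfy $0<c_1\le\dots\le c_J$.

The terrace is \textbf{minimal} if, for each $i$, every front $V$ with $V(+\infty)=p_{i-1}$ has speed at least $c_i$, with equality only when $V$ is a time shift of $U_i$.
\end{definition}

In a minimal terrace one starts from $p$, descends along the slowest available front, and repeats. There is therefore at most one, up to time shifts. In \cite{DGM} minimality is defined through steepness, which is a one-dimensional notion. In the setting of that paper the two terraces agree, since both attract the solutions with Heaviside type data.

For $N=1$, it is proved in \cite{DGM} that invasion alone implies the existence of a minimal terrace and the convergence to it of solutions with Heaviside type data; see also Giletti and Matano \cite{GM}. For homogeneous equations, Pol\'a\v cik \cite{Po1,Po2} treats general front-like data, and Du and Matano \cite{DM} treat localized data in $\R^N$. These works rest on the fact that the number of intersections of two solutions of a one-dimensional equation does not increase. A periodic medium in $\R^N$ admits no reduction to such an equation.

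The closest results in our setting are due to Giletti and Rossi. In \cite{GR1} they construct terraces in $\R^N$ when the stable steady states are finite in number, are linearly stable and include $0$ and $p$, under further conditions on the unstable ones. In \cite{GR2} they assume in addition that every other steady state is linearly unstable and that no speed vanishes. They prove that the terrace is unique and that it locates the transitions of front-like solutions up to $o(t)$. Convergence to the profiles is left open in \cite[Remark 2.3]{GR2}, where an approach along subsequences is outlined for distinct speeds. The same remark conjectures that a plateau also opens between two fronts of equal speed.

\subsection{Main results}

\begin{theorem}[Existence]\label{th:exist}
Under Assumption \ref{ass}, there is a minimal propagating terrace $((p_i)_{0\le i\le J},(U_i)_{1\le i\le J})$, unique up to time shifts of its fronts. Each $U_i$ is increasing. For $0\le i<J$ and small $\eps>0$, the solution starting from $p_i-\eps$ converges uniformly to $p_i$; thus $p_i$ is isolated and stable from below.
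\end{theorem}

We write $x'=x-(x\cdot e)e$ for the transverse variable.

\begin{theorem}[Convergence]\label{th:conv}
Under Assumption \ref{ass}, there are functions $m_i(t)=o(t)$, $1\le i\le J$, with
\begin{equation}\label{separation}
c_{i+1}(t-m_{i+1}(t))-c_i(t-m_i(t))\to+\infty\quad\text{as }t\to+\infty\qquad(1\le i<J),
\end{equation}
such that every solution $u$ with a front-like datum $u_0$ has the following properties.
\begin{enumerate}[(i)]
\item $\Omega(u)$ consists exactly of the $p_i$ and of the time shifts of the $U_i$.
\item There are bounded functions $\zeta_i(t,x')$ such that
\[
\lim_{t\to+\infty}\ \sup_{x\in\R^N}\Big|u(t,x)-\sum_{i=1}^J\Big(U_i\big(t-m_i(t)+\zeta_i(t,x'),x\big)-p_i(x)\Big)\Big|=0.
\]
\item Suppose that $u_0(\cdot+k)\le u_0$ for all $k\in\Z^N$ with $k\cdot e\ge0$, as is the case for Heaviside type data. Then the $\zeta_i$ can be chosen independent of $x'$.
\end{enumerate}
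\end{theorem}

The dependence on $x'$ cannot be removed in general, since $u_0$ may coincide with different Heaviside type data in distant transverse regions.

\begin{remark}\label{rem:tails}
Let $\kappa_0(\lambda)$ be the principal eigenvalue at the state $0$, defined in Section \ref{sec:barriers}. Our proof allows the second condition in \eqref{frontlike} to be replaced by either of the following:
\begin{enumerate}[(a)]
\item $u_0=O(e^{-\lambda x\cdot e})$ as $x\cdot e\to+\infty$, for some $\lambda>0$ with $\kappa_0(\lambda)<c_J\lambda$;
\item $\kappa_0(0)<0$, that is, $0$ is linearly stable, and $\limsup_{x\cdot e\to+\infty}u_0$ is small enough.
\end{enumerate}
\end{remark}

So the existence and convergence theorems of \cite{DGM} hold in every dimension, and for general front-like data. For terraces with positive speeds, Theorem \ref{th:conv} settles the two questions of \cite{GR2} recalled above; the solutions considered there satisfy $(b)$ after a finite time. The following special case is immediate.

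\begin{corollary}[Single front]\label{cor:single}
Suppose that Assumption \ref{ass} holds and that no steady state $0<q<p$ is both isolated and stable from below. Then there is a slowest front $U$ among those with $U(+\infty)=p$. It is unique up to time shifts, it is increasing, and $U(-\infty)=0$. A solution with Heaviside type datum satisfies $\|u(t,\cdot)-U(t-m(t),\cdot)\|_{L^\infty(\R^N)}\to0$ for some $m(t)=o(t)$.
\end{corollary}

This applies to pulled, pushed and degenerate monostable fronts, to combustion fronts, and to bistable fronts with degenerate states. One ingredient of the proof is a Liouville theorem, which needs neither Assumption \ref{ass} nor any hypothesis on the limit states.

\begin{theorem}[Liouville property]\label{th:liouville}
An entire solution of \eqref{E} that lies between two time shifts of an increasing front $W$ is a time shift of $W$.
\end{theorem}

Results of this kind were known when $f$ is nonincreasing in $u$ near the limit states \cite{BH12}, for homogeneous monostable equations \cite{BH07}, and for periodic KPP equations on the line \cite{HNRR}.

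We do not treat zero or negative speeds, which \cite{GR1} allows, nor drift terms or compactly supported data. We also do not determine the $m_i$, which are unbounded already for the KPP equation.

\paragraph{Plan of the paper}
Section \ref{sec:prelim} collects comparison tools and proves Lemma \ref{lem:fund}, which takes the place of the intersection number:
\begin{quote}
\emph{If an entire solution increases under all sufficiently large translations in an open convex cone containing the positive time axis, then it increases under every translation in that cone.}
\end{quote}
The lemma turns an estimate on average speeds, with an error $o(t)$, into an exact inequality to which the strong maximum principle applies. The section ends with the construction of a monotone reference solution $\uh$. In Section \ref{sec:orbits} we show that $\Omega(\uh)$ contains only finitely many steady states, and we prove Theorem \ref{th:liouville}. In Section \ref{sec:terrace} we extract the fronts from $\Omega(\uh)$ one at a time, starting from the top, and then compare general solutions with $\uh$.

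\section{Preliminaries}\label{sec:prelim}

Let $Q=[0,1]^N$, and let $\Lambda$ bound $|\partial_uf|$ for $-1\le u\le1+\max p$. Solutions of \eqref{E}, their differences and their time derivatives satisfy linear equations
\begin{equation}\label{linear}
\partial_tw=\dv(A\nabla w)+b(t,x)w,\qquad|b|\le\Lambda.
\end{equation}
We use freely the maximum principle, the Harnack inequality and the interior H\"older estimates for \eqref{linear}; see \cite{Li}. Their constants do not depend on $b$. Since $f$ is only $C^1$, time derivatives and the eigenfunctions below are strong solutions, which is enough for these tools. In particular, two ordered entire solutions that touch are equal, and an entire solution with $\partial_tv\ge0$ is either stationary or satisfies $\partial_tv>0$.

\subsection{Barriers and comparison principles}\label{sec:barriers}

For a steady state $q$ let $L_q=\dv(A\nabla\,\cdot)+\partial_uf(x,q)$. For $\lambda\ge0$, the Krein--Rutman theorem gives a number $\kappa_q(\lambda)$ and a periodic function $\varphi$, with $\min\varphi=1$, such that
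\[
L_q(e^{-\lambda x\cdot e}\varphi)=\kappa_q(\lambda)\,e^{-\lambda x\cdot e}\varphi .
\]
Multiply by $e^{\lambda x\cdot e}\varphi$ and integrate over $Q$. Since $A$ is symmetric,
\[
\kappa_q(\lambda)\int_Q\varphi^2=\int_Q\big(-\nabla\varphi\cdot A\nabla\varphi+\partial_uf(x,q)\varphi^2+\lambda^2(e\cdot Ae)\varphi^2\big).
\]
The Rayleigh formula for $\kappa_q(0)$ then gives
\begin{equation}\label{quadratic}
\kappa_q(\lambda)\le\kappa_q(0)+\|A\|_\infty\lambda^2 .
\end{equation}
If $\mu>\kappa_q(\lambda)$ and $\delta>0$ is small, the function $E=e^{\mu t-\lambda x\cdot e}\varphi(x)$ satisfies
\begin{equation}\label{barrier}
\partial_tE-\dv(A\nabla E)\ge(\partial_uf(x,z)+\delta)E\qquad\text{whenever }|z-q(x)|\le\delta .
\end{equation}
We call $(E,\delta)$ a \textbf{barrier at $q$}. One may decrease $\delta$ or multiply $E$ by a positive constant. If $\lambda>0$ and $\mu=\lambda c$, we say that the barrier has \textbf{speed} $c$. By \eqref{quadratic}, \emph{if $\kappa_q(0)\le0$, there are barriers at $q$ of every speed $c>0$.}

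\begin{lemma}\label{lem:ancient}
Let $v_1,v_2$ be entire solutions, let $(E,\delta)$ be a barrier at $q$, and let $O$ be a union of connected components of $\{v_1>v_2,\ t<t_0\}$. Assume that $|v_1-q|\le\delta$ and $|v_2-q|\le\delta$ in $O$. Then $O$ is empty in each of the following cases:
\begin{enumerate}[(i)]
\item $(v_1-v_2)/E\to0$ as $t\to-\infty$, uniformly in $O$;
\item $E$ has speed $c$, and $O\subset\{x\cdot e\le c't+C\}$ for some $c'>c$ and some $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{barrier}, $E$ is a supersolution in $O$ of the linear equation satisfied by $v_1-v_2$. This difference vanishes on $\partial O\cap\{t<t_0\}$. In case $(i)$ the maximum principle gives $v_1-v_2\le\eps E$ in $O$ for every $\eps>0$. In case $(ii)$, $E\to+\infty$ uniformly in $O$ as $t\to-\infty$, so $(i)$ holds.
\end{proof}

The next lemma will show that the steady states we meet admit such barriers.

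\begin{lemma}\label{lem:unstable}
If $\kappa_q(0)>0$, there are a ball $B$ centered at $0$ and stationary supersolutions $g$ of \eqref{E} in $B$, arbitrarily close to $q$ in $C(\overline B)$, with $g>q$ on $\partial B$ and $g(0)<q(0)$. Consequently, the upper state $r=V(+\infty)$ of any front $V$ satisfies $\kappa_r(0)\le0$.
\end{lemma}

\begin{proof}
By the Rayleigh formula, the principal Dirichlet eigenvalue of $L_q$ in a ball $B$ of large radius $R$ is positive. Let $\varphi_B>0$ be the eigenfunction and put
\[
\chi=1-K_1(R^2-|x|^2)^2-K_2\varphi_B .
\]
For $K_1$ large, $L_q\chi<0$ in a neighborhood of $\partial B$ that does not depend on $K_2\ge0$. For $K_2$ large we then have $\max_{\overline B}L_q\chi<0$ and $\chi(0)<0$. So $g=q+\eps\chi$ has the required properties for small $\eps>0$.

If $q=V(+\infty)$, we can choose $g\ge V(0,\cdot)$ in $B$. Since $V<q<g$ on $\partial B$, comparison gives $V(t,0)\le g(0)<q(0)$ for all $t>0$, which is absurd.
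\end{proof}

We also need a version of the sub- and supersolutions of Fife and McLeod \cite{FM}. Given $\delta$, let $\chi$ now denote a smooth function with $0\le\chi\le1$, equal to $1$ on $[-\delta/4,\delta/4]$ and to $0$ outside $(-\delta/2,\delta/2)$.

\begin{lemma}\label{lem:FM}
Let $w$ be a solution of \eqref{E} for $t>-1$ with $\partial_tw\ge0$. Let $(E,\delta)$ be a barrier at $q$ and put $F=\chi(w-q)E$. Assume that, for some $\omega,\beta,K>0$,
\[
\partial_tw\ge\omega\quad\text{and}\quad E\le Ke^{-\beta t}\qquad\text{on }S=\{t\ge0,\ \delta/4\le|w-q|\le\delta/2\}.
\]
Then for $0<\eps\le\eps_0$ there are increasing functions $\varrho_\pm$, with $\varrho_\pm(0)=0$ and $t-1\le\varrho_-(t)\le t\le\varrho_+(t)\le t+1$, such that
\[
(w+\eps F)(\varrho_+(t),x)\qquad\text{and}\qquad(w-\eps F)(\varrho_-(t),x)
\]
are respectively a supersolution and a subsolution of \eqref{E} wherever $\eps F(\varrho_\pm(t),x)\le\delta/2$. The number $\eps_0>0$ depends only on the equation and on $q,\lambda,\mu,\delta,\omega,\beta,K$. The same holds if $F$ is a sum of two such terms with disjoint supports.
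\end{lemma}

\begin{proof}
Let $\mathcal N[P]=\partial_tP-\dv(A\nabla P)-f(x,P)$ and $P=w\pm\eps F$. Outside $S$ we have locally $F=0$ or $F=E$. There, if $\eps F\le\delta/2$, \eqref{barrier} gives
\[
\pm\mathcal N[P]\ge\eps\delta F,\qquad\partial_tP\ge-\eps|\mu|F .
\]
On $S$, parabolic estimates give $\pm\mathcal N[P]\ge-C\eps e^{-\beta t}$ and, for small $\eps$, $\partial_tP\ge\omega/2$. Define $\varrho_\pm$ by $\varrho_\pm'=1\pm(2C/\omega)\eps e^{-\beta\varrho_\pm}$. This change of time adds $(2C/\omega)\eps e^{-\beta\varrho_\pm}\partial_tP$ to $\pm\mathcal N[P]$. For small $\eps$ the sum is nonnegative in both regions, and $|\varrho_\pm(t)-t|\le1$.
\end{proof}

The last tool is familiar from the theory of the lap number \cite{Ma}, but it holds in all dimensions.

\begin{lemma}\label{lem:curve}
Let $w$ be a bounded classical solution of \eqref{linear}, continuous on $[0,t_1]\times\R^N$, with $w(t_1,x_1)>0$. There is a continuous curve $\xi:[0,t_1]\to\R^N$ with $\xi(t_1)=x_1$ and $w(t,\xi(t))>0$ for all $t$.
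\end{lemma}

\begin{proof}
Let $O$ be the set of points of $[0,t_1)\times\R^N$ that can be joined to $(t_1,x_1)$ by a curve, parametrized by time, on which $w>0$. If $X\in\overline O$ and $w(X)>0$, all points close to $X$ and earlier in time belong to $O$. So, for $C$ large, the function $e^{-(\Lambda+1)t}w-\eps(\sqrt{1+|x|^2}+Ct)$ cannot attain a positive maximum over $\overline O$ at a positive time. Taking $\eps$ small, we find a point of $\overline O\cap\{t=0\}$ where $w>0$. It follows that $O$ meets $\{t=0\}$.
\end{proof}

\subsection{A fundamental lemma on entire solutions}

\begin{lemma}\label{lem:fund}
Let $v$ be an entire solution of \eqref{E}, and let $\cC\subset\R\times\R^N$ be an open convex cone containing $(1,0)$. Assume that, for every closed cone $\cC'\subset\cC\cup\{0\}$, one has $v^\gamma\ge v$ for all $\gamma\in\cC'\cap G$ of sufficiently large norm. Then $v^\gamma\ge v$ for all $\gamma\in\overline{\cC}\cap G$.
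\end{lemma}

The proof uses the sliding method \cite{BN} in the time variable, as in \cite{BH12,GH}. The usual difficulty is that the contact may occur at infinity, where $v$ is almost stationary. This is normally where hypotheses on $f$ enter. We avoid them by measuring all differences against an increment of $v$ itself.

\begin{proof}
The set $\cK=\{\gamma\in G:v^\gamma\ge v\}$ is closed. By assumption there is $T\ge1$ such that
\begin{equation}\label{coarse1}
(\tau,k)\in\cK\quad\text{whenever }\tau\ge T(1+|k|).
\end{equation}
The assumption also gives
\begin{equation}\label{coarse2}
m\gamma+\gamma'\in\cK\quad\text{for }\gamma\in\cC\cap G,\ \gamma'\in G\text{ and all large integers }m.
\end{equation}
It is enough to prove that $\cC\cap G\subset\cK$, because $\overline\cC+(\eps,0)\subset\cC$ for $\eps>0$.

Suppose that some $(\tau_0,k)\in\cC\cap G$ is not in $\cK$. Let $\tau_*=\sup\{\tau:(\tau,k)\notin\cK\}$ and $\gamma_*=(\tau_*,k)$. Then $\gamma_*\in\cK\cap\cC$. There are numbers $\tau_n<\tau_*$ tending to $\tau_*$, $G$-translates $v_n$ of $v$ and points $x_n\in Q$ such that
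\begin{equation}\label{contact}
v_n(\tau_n,x_n+k)<v_n(0,x_n).
\end{equation}
Each $v_n$ has the same set $\cK$ as $v$.

\medskip\noindent\emph{Step 1: normalization.}
There are $l\in\Z^N$ and $b_n\to b>0$ such that
\[
v_n(b_n,x_n+l)\le v_n(0,x_n).
\]
If $\tau_*>0$, this is \eqref{contact}. If $\tau_*\le0$, then $\cC\cap G$ contains an element with negative time component. By \eqref{coarse2}, $\cK$ then contains some $(-b,-l)$ with $b>0$, and we take $b_n=b$.

Put $T'=T(2+|l|)$ and
\[
a_n=v_n(0,x_n)-v_n(-T',x_n),\qquad d_n(t,x)=v_n(t,x)-v_n(t-T,x)\ge0 .
\]
For large $n$, \eqref{coarse1} gives $v_n(b_n-T,x_n+l)\ge v_n(-T',x_n)$. Hence $d_n(b_n,x_n+l)\le a_n$. If $a_n=0$, then $d_n\equiv0$, so $v$ is $T$-periodic in time and \eqref{coarse1} yields $\cK=G$, a contradiction. So $a_n>0$. By the Harnack inequality, $d_n/a_n$ is bounded as $n\to\infty$ on each compact subset of $\{t<b\}$.

\medskip\noindent\emph{Step 2: short increments are small compared with $a_n$.}
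For $0<h\le1$ let
\[
g_{n,h}(t,x)=\frac{v_n(t,x)-v_n(t-h,x)}{a_n}.
\]
By \eqref{coarse1}, $v_n(t,x)\ge v_n(t-h-T,x)$ and $v_n(t-h,x)\ge v_n(t-2T,x)$. Therefore
\[
-d_n(t-h,x)\le a_ng_{n,h}(t,x)\le d_n(t,x)+d_n(t-T,x).
\]
So the $g_{n,h}$ are locally bounded in $\{t<b\}$, uniformly in $h$ and in large $n$. They solve equations of the form \eqref{linear}, and $b>0$. Hence they are uniformly H\"older continuous on $[-1,0]\times Q$, with some exponent $\theta>0$. For $m=\lfloor h^{-1/2}\rfloor$ we have
\[
\sum_{i=0}^{m-1}g_{n,h}(-ih,x_n)=g_{n,mh}(0,x_n).
\]
Thus $|g_{n,h}(0,x_n)|\le C/m+C(mh)^\theta$, which tends to $0$ with $h$, uniformly in $n$.

\medskip\noindent\emph{Step 3: conclusion.}
Let $w_n=v_n^{\gamma_*}-v_n\ge0$ and $h_n=\tau_*-\tau_n$. By \eqref{contact} and Step 2,
\[
w_n(-h_n,x_n)\le v_n(0,x_n)-v_n(-h_n,x_n)=o(a_n).
\]
The Harnack inequality gives $w_n=o(a_n)$ on compact subsets of $\{t<0\}$. By \eqref{coarse2}, fix $m$ with $m\gamma_*-(T',0)\in\cK$. Write $X_n=(0,x_n)$ and $X_n'=(-T',x_n)$. If $\tau_*>0$, we use $v_n(X_n')\ge v_n(X_n-m\gamma_*)$ to get
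\[
a_n\le v_n(X_n)-v_n(X_n-m\gamma_*)=\sum_{i=1}^mw_n(X_n-i\gamma_*)=o(a_n).
\]
If $\tau_*\le0$, we use $v_n(X_n)\le v_n(X_n'+m\gamma_*)$ to get
\[
a_n\le v_n(X_n'+m\gamma_*)-v_n(X_n')=\sum_{i=0}^{m-1}w_n(X_n'+i\gamma_*)=o(a_n).
\]
Both are impossible.
\end{proof}

\subsection{A monotone solution that spreads with positive speed}

From now on Assumption \ref{ass} is in force, except in Section \ref{sec:samespeed}. We fix $k_0\in\Z^N$ with $\ell:=k_0\cdot e>0$.

\begin{lemma}\label{lem:uhat}
There are a solution $\uh$ with a continuous initial datum $\psi$, and constants $M,T,C,c^*>0$, with the following properties, where $c_0=\ell/T$.
\begin{enumerate}[(i)]
\item $\sup(\psi-p)<0$, $\psi=0$ on $\{x\cdot e\ge M\}$, and $\uh\le Ce^{-(x\cdot e-c^*t)}$.
\item $\uh^\gamma\ge\uh$ when $\gamma=(\tau,k)$ with $\tau\ge0$ and $k\cdot e\le0$, and also when $\gamma=(T,k_0)$.
\item $\sup_{x\cdot e\le3c_0t/4}|\uh(t,x)-p(x)|\to0$ as $t\to+\infty$.
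\end{enumerate}
\end{lemma}

\begin{proof}
Let $h$ be the solution with datum $g=(p-\eta)\min\{1,(1-x\cdot e)^+\}$. By comparison, $h(t,x+k)\le h(t,x)$ when $k\cdot e\ge0$. With Assumption \ref{ass}, this shows that $h(t,\cdot)\to p$ uniformly on each half-space $\{x\cdot e\le y\}$. Also $h\le Ce^{-(x\cdot e-c^*t)}$, since the right-hand side is a supersolution of \eqref{linear} for large $c^*$.

Choose $T_0>0$ such that $h(T_0,\cdot)\ge p-\eta/2$ on $\{x\cdot e\le1\}$, and let $\eps=\eta e^{-\Lambda T_0}/2$. Then $w=(h-\eps e^{\Lambda t})^+$ is a subsolution and $w(T_0,\cdot)\ge g$. Put
\[
\psi=\max_{0\le t\le T_0}w(t,\cdot).
\]
Property $(i)$ follows, with a larger $C$. Moreover $\psi(\cdot+k)\le\psi$ for $k\cdot e\ge0$, and $\uh\ge h$.

Let $0\le\tau\le T_0$. For $t\in[\tau,T_0]$, comparison gives $\uh(\tau,\cdot)\ge w(t,\cdot)$. For $t\in[0,\tau]$, it gives first $\uh(\tau-t,\cdot)\ge w(T_0,\cdot)\ge g$, and then $\uh(\tau,\cdot)\ge h(t,\cdot)\ge w(t,\cdot)$. Thus $\uh(\tau,\cdot)\ge\psi$, and $\uh$ is nondecreasing in time. By $(i)$ and the uniform convergence on half-spaces, $\uh(T,\cdot+k_0)\ge\psi$ for some $T$. This proves $(ii)$.

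Finally $\uh(t,x)\ge\uh(t-jT,x-jk_0)$ for $0\le jT\le t$. Taking $j=\lceil3t/(4T)\rceil$ gives $(iii)$.
\end{proof}

By the strong maximum principle, $\partial_t\uh>0$ and $\uh(t,x+k_0)<\uh(t,x)$ for $t>0$. We write $\Omega=\Omega(\uh)$. Its elements inherit property $(ii)$.

We record one consequence of $(ii)$. Let $L=\ell+\sqrt N$, let $g$ be periodic, and let $v$ be a $G$-translate of $\uh$ or an element of $\Omega$. Then
\begin{equation}\label{past}
v(t_1,\cdot)\le g\text{ on }Q\quad\Longrightarrow\quad v\le g\text{ on }\{t\le t_1,\ x\cdot e\ge c_0(t-t_1)+L\},
\end{equation}
wherever $v$ is defined. Indeed, write $x=\bar x+k$ with $\bar x\in Q$, and let $j=\lfloor(t_1-t)/T\rfloor$. Then $(k+jk_0)\cdot e\ge0$, so $v(t,x)\le v(t_1,x+jk_0)\le v(t_1,\bar x)$.

\section{Steady states and fronts among the limit orbits}\label{sec:orbits}

\subsection{Finiteness of the set of limiting steady states}

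Let $\Sigma$ be the set of stationary elements of $\Omega$. They are periodic by Lemma \ref{lem:uhat}$(ii)$, and $0,p\in\Sigma$. Every other $v\in\Omega$ satisfies $\partial_tv>0$ and has limits $v(\pm\infty)\in\Sigma$ as $t\to\pm\infty$.

The idea of isolating a steady state by a barrier that moves more slowly than the solution comes from \cite{DGM}, where it is combined with steepness. Here \eqref{past} is enough.

\begin{lemma}\label{lem:tail}
Let $(E,\delta)$ be a barrier at $q$, of speed $c_0/2$ and exponent $\lambda$. There is $C$ with the following property. If $q'$ is a steady state with $|q'-q|\le\delta/2$, if $v\in\Omega\setminus\{p\}$, and if $v(0,\cdot)\le q'+\eps$ on $Q$ with $0<\eps\le\delta/4$, then
\[
v(0,x)\le q'(x)+C\eps e^{-\lambda x\cdot e}\qquad\text{for }x\cdot e\ge L.
\]
\end{lemma}

\begin{proof}
Let $u_n=\uh^{(t_n,k_n)}\to v$. Since $v\ne p$, Lemma \ref{lem:uhat}$(iii)$ gives $k_n\cdot e\ge2c_0t_n/3$ for large $n$. By \eqref{past}, for large $n$ we have $u_n\le q'+2\eps$ in
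\[
H_n=\{-t_n\le t\le0,\ x\cdot e\ge c_0t/2+L\}.
\]
Also $u_n=0$ on $H_n\cap\{t=-t_n\}$, by Lemma \ref{lem:uhat}$(i)$. In $H_n\cap\{u_n>q'\}$ both $u_n$ and $q'$ are within $\delta$ of $q$. The maximum principle gives $u_n-q'\le2\eps e^{\lambda L}E$ in $H_n$. Let $n\to\infty$.
\end{proof}

\begin{lemma}\label{lem:finite}
The set $\Sigma$ is finite, and $\kappa_q(0)\le0$ for every $q\in\Sigma\setminus\{0\}$.
\end{lemma}

\begin{proof}
Let $q\in\Sigma\setminus\{0\}$ and $\uh^{(t_n,k_n)}\to q$. We may assume that $k_n\cdot e\to+\infty$; this is automatic if $q\ne p$, and can be arranged if $q=p$. Suppose that $\kappa_q(0)>0$, and take $B$ and $g>0$ from Lemma \ref{lem:unstable}. For large $n$, the function $\uh(t,k_n+\cdot)$ vanishes in $B$ at $t=0$. By monotonicity in time, it stays below $g$ on $\partial B$ for $t\le t_n$. Hence $\uh(t_n,k_n)\le g(0)<q(0)$, a contradiction.

Since $\Sigma$ is compact, it remains to exclude a sequence of distinct $q_n\in\Sigma\setminus\{0,p\}$ converging uniformly to some $q\in\Sigma$. We would have $\kappa_q(0)\le0$. This was just proved if $q\ne0$. If $q=0$, it holds because $\dv(A\nabla\,\cdot)+f(x,q_n)/q_n$ has periodic principal eigenvalue $0$, and $f(x,q_n)/q_n\to\partial_uf(x,0)$ uniformly. So Lemma \ref{lem:tail} applies with $v=q_n$ and $q'=q_m$, for all large $n$ and $m$. By periodicity it gives $q_n\le q_m$. Exchanging $n$ and $m$ gives $q_n=q_m$, a contradiction.
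\end{proof}

\subsection{Tails of the limiting fronts}

Let $w\ge0$ be a $\Gamma_c$-invariant entire solution of \eqref{linear}. For every $R>0$ there is $C_R$ such that
\begin{equation}\label{harnack}
w(X)\le C_R\,w(X')\quad\text{whenever the phases of $X$ and $X'$ differ by at most $R$.}
\end{equation}
Indeed, some $\Gamma_c$-translate of $X'$ is at a bounded distance from $X$ and at least one unit later in time, so the Harnack inequality applies.

\begin{lemma}\label{lem:growth}
Let $W\in\Omega$ be a front and $q=W(-\infty)$. For every $s_1\in\R$ there is $\beta>0$ such that
\begin{equation}\label{growth}
\partial_tW\ge\beta\,(W-q)\qquad\text{on }\{s\le s_1\}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\nu(s)=\max_x(\widetilde W(s,x)-q(x))$. We claim that, for some $C,\theta>0$,
\begin{equation}\label{decay}
\nu(s-h)\le Ce^{-\theta h}\nu(s)\qquad\text{for all very negative $s$ and all large $h$.}
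\end{equation}
If $\kappa_q(0)\le0$, this follows from \eqref{harnack} and Lemma \ref{lem:tail}, applied with $q'=q$, $v=W^s$ and $\eps=\max_Q(W(s,\cdot)-q)$.

Otherwise $q=0$, by Lemma \ref{lem:finite}. Then $L_0$ has a positive principal Dirichlet eigenvalue $2\theta$ in some ball $B$, with eigenfunction $\varphi_B$ and $\max\varphi_B=1$. For very negative $s$ we have $f(x,W)\ge(\partial_uf(x,0)-\theta)W$ in $(-\infty,s]\times B$. Hence $W(s,\cdot)\ge e^{\theta h}\varphi_B\min_{\overline B}W(s-h,\cdot)$ in $B$, and \eqref{harnack} gives \eqref{decay}.

By \eqref{decay} and \eqref{harnack}, we can fix $h$ such that $\widetilde W(s-h,\cdot)-q\le\frac12(\widetilde W(s,\cdot)-q)$ for very negative $s$. Applying \eqref{harnack} to $\partial_tW$, we get
\[
\widetilde W(s,x)-q(x)\le2\int_{s-h}^s\partial_s\widetilde W(s',x)\,ds'\le C\,\partial_s\widetilde W(s,x).
\]
On a bounded range of phases, $\partial_tW$ is bounded below by a positive constant.
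\end{proof}

\subsection{Fronts with the same speed and the Liouville theorem}\label{sec:samespeed}

\begin{lemma}\label{lem:halfspace}
Let $V_1,V_2$ be fronts with the same speed, at least one of them increasing. Assume that $V_1(\pm\infty)\le V_2(\pm\infty)$.
\begin{enumerate}[(i)]
\item If $V_1\le V_2$ on $\{s=s_0\}$, then $V_1\le V_2$ on $\{s\ge s_0\}$.
\item If $V_1(-\infty)\ne V_2(-\infty)$, then $V_1(+\infty)\le V_2(-\infty)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $c$ be the speed and $r=V_1(+\infty)$. By Lemma \ref{lem:unstable} there is a barrier $(E,\delta)$ at $r$ of speed $c/2$. Choose $s_1>s_0$ with $V_2\ge r-\delta$ on $\{s\ge s_1\}$. For $a\ge0$, put $w_a=V_2-V_1^{-a}$ if $V_1$ is increasing, and $w_a=V_2^a-V_1$ otherwise.

If $w_a\ge0$ on the strip $\{s_0\le s\le s_1\}$, then $w_a\ge0$ on $\{s\ge s_0\}$. Indeed, on $\{w_a<0,\ s>s_1\}$ both solutions lie in $[r-\delta,r]$, and Lemma \ref{lem:ancient}$(ii)$ applies with any $t_0$.

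The strip is compact modulo $\Gamma_c$, so $w_a\ge0$ there for large $a$. Let $a_*\ge0$ be the least $a$ with this property. If $a_*>0$, then $w_{a_*}>0$ on $\{s=s_0\}$, hence on $\{s\ge s_0\}$ by the strong maximum principle. By compactness $a_*$ could be decreased. So $a_*=0$, which is $(i)$.

In case $(ii)$ we have $V_1(-\infty)<V_2(-\infty)$. For any $a$, we can apply $(i)$ to $V_1^a$ and $V_2$ with $s_0$ arbitrarily negative. So $V_1^a\le V_2$ everywhere. Let $a\to+\infty$, and then $t\to-\infty$.
\end{proof}

\begin{lemma}\label{lem:unique}
Let $W$ be an increasing front, and let $V$ be a front with the same speed and the same limit states. Assume that $V$ lies between two time shifts of $W$, or that $W$ satisfies \eqref{growth}. Then $V$ is a time shift of $W$.
\end{lemma}

\begin{proof}
For $s_0\in\R$, let $a=a(s_0)$ be the largest and $b=b(s_0)$ the smallest number such that $W^a\le V\le W^b$ on $\{s=s_0\}$. Equality holds at some points $X_a$ and $X_b$ of this hyperplane, respectively. By Lemma \ref{lem:halfspace}$(i)$ the inequalities extend to $\{s\ge s_0\}$. So, as $s_0$ decreases, $a$ does not increase and $b$ does not decrease.

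The difference $b-a$ is bounded as $s_0\to-\infty$. This is clear under the first hypothesis. Under the second, let $q=W(-\infty)$. Since $(V-q)(X_b)\to0$, we have $s_0+b\to-\infty$. Then \eqref{growth}, together with \eqref{harnack} for $W-q$, gives
\[
(V-q)(X_b)=(W^b-q)(X_b)\ge e^{\beta(b-a)}(W^a-q)(X_b)\ge C^{-1}e^{\beta(b-a)}(V-q)(X_a).
\]
The bound follows from \eqref{harnack} for $V-q$.

Thus $a$ and $b$ have finite limits $a_*\le b_*$, and $W^{a_*}\le V\le W^{b_*}$. Let $w=V-W^{a_*}\ge0$. By \eqref{harnack} for $\partial_tW$,
\[
w(X_a)\le C(a-a_*)\,\partial_tW(X_a),\qquad w(X_b)\ge C^{-1}(b-a_*)\,\partial_tW(X_a).
\]
Now \eqref{harnack} for $w$ yields $b-a_*\le C'(a-a_*)\to0$. Hence $a_*=b_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:liouville}]
Let $c$ be the speed of $W$, and let $W^a\le v\le W^b$. If $\gamma=(\tau,k)$ satisfies $\tau-k\cdot e/c\ge b-a$, then
\[
v^\gamma\ge W^{a+\tau-k\cdot e/c}\ge W^b\ge v .
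\]
So Lemma \ref{lem:fund} applies with the half-space $\cC=\{(\tau,\xi):\xi\cdot e<c\tau\}$. It gives $v^\gamma\ge v$ for all $\gamma$ in the group $\Gamma_c$, and therefore $v^\gamma=v$. Thus $v$ is a front of speed $c$, and Lemma \ref{lem:unique} concludes the proof.
\end{proof}

\section{Convergence to a propagating terrace}\label{sec:terrace}

We call $r\in\Sigma$ \textbf{separating} if every $v\in\Omega$ satisfies $v\le r$ or $v\ge r$. Clearly $p$ is separating. The following proposition builds one step of the terrace.

\begin{proposition}\label{prop:step}
Let $r\in\Sigma\setminus\{0\}$ be separating. There are a front $W\in\Omega$ with $W(+\infty)=r$, of some speed $c$, and a function $Y$ with $Y(t)/t\to c$, such that the following hold with $r'=W(-\infty)$.
\begin{enumerate}[(i)]
\item If $v\in\Omega$ and $v\le r$, then $v^{(\tau,k)}\ge v$ whenever $\tau\ge0$ and $k\cdot e\le c\tau$.
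\item Let $t_n\to+\infty$ and $\uh^{(t_n,k_n)}\to v$. If $k_n\cdot e-Y(t_n)$ tends to $-\infty$, then $v\ge r$. If it is bounded, then $v$ is a time shift of $W$. If it tends to $+\infty$, then $v\le r'$.
\end{enumerate}
In particular, $r'$ is separating.
\end{proposition}

The proof occupies the next two subsections.

\subsection{A front below a separating state}\label{sec:front}

By Lemma \ref{lem:finite} we can fix $\rho>0$ such that every $q\in\Sigma$ with $q<r$ satisfies $q<r-\rho$. We also fix a barrier $(E,\delta)$ at $r$ of speed $c_0/2$, with exponent $\lambda$ and $\delta\le\rho/2$.

\paragraph{Step 1: arrival times.}
As in \cite{DGM}, we observe the solution when a given level reaches successive cells. Fix an integer $j_0\ge M/\ell$. For $j\ge j_0$ define $\vartheta_j$ and $u_j$ by
\[
\uh(\vartheta_j,jk_0)=r(0)-\rho,\qquad u_j=\uh^{(\vartheta_j,jk_0)}.
\]
By Lemma \ref{lem:uhat}, $0<\vartheta_{j+1}-\vartheta_j\le T$ and $\vartheta_j\ge j\ell/c^*-C$. Let $\vartheta$ be the piecewise affine function with $\vartheta(j\ell)=\vartheta_j$, extended by a constant for $y\le j_0\ell$. It is nondecreasing, with Lipschitz constant at most $1/c_0$.

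Let $\cA\subset\Omega$ be the compact set of limit points of $(u_j)$. Each $v\in\cA$ has $v(0,0)=r(0)-\rho$. Since $r$ is separating, $v<r$. By the choice of $\rho$,
\[
\partial_tv>0,\qquad v(+\infty)=r,\qquad v(-\infty)<r-\rho .
\]
We deduce two estimates. For each $R\ge0$ there are $\rho_R>0$ and $\bar y_R$, and for each $\eps>0$ there is $R_\eps>0$, such that
\begin{align}
\uh(t,x)&\le r(x)-\rho_R&&\text{if }x\cdot e\ge\bar y_R\text{ and }0\le t\le\vartheta(x\cdot e)+R,\label{F1}\\
\uh(t,x)&\ge r(x)-\eps&&\text{if }t\ge\vartheta(x\cdot e)+R_\eps.\label{F2}
\end{align}
Indeed, write $x=\bar x+k$ with $\bar x\in Q$, and let $j=\lfloor k\cdot e/\ell\rfloor$. For large $x\cdot e$,
\begin{equation}\label{cells}
u_{j+1}(t-\vartheta_{j+1},\bar x)\le\uh(t,\bar x+k)\le u_j(t-\vartheta_j,\bar x),
\end{equation}
and $\vartheta_j,\vartheta_{j+1}$ are at a bounded distance from $\vartheta(x\cdot e)$. Then \eqref{F1} follows from monotonicity in time and the compactness of $\cA$. By Dini's theorem, $v(t,\cdot)\to r$ on $Q$ uniformly in $v\in\cA$. This gives \eqref{F2} for large $x\cdot e$. For the other $x$, it follows from Lemma \ref{lem:uhat}$(iii)$.

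The function
\[
\sigma(h)=\sup_{y\in\R}\big(\vartheta(y+h)-\vartheta(y)\big),\qquad h\ge0,
\]
is nondecreasing and subadditive. We define the speed $c\in[c_0,c^*]$ by
\begin{equation}\label{speed}
\frac1c=\lim_{h\to+\infty}\frac{\sigma(h)}h .
\end{equation}

\paragraph{Step 2: proof of $(i)$.}
Let $\rho'=\min\{\rho_0,\delta\}$, $y_0=\max\{\bar y_0,\ j_0\ell+4\sqrt N\}$ and
\[
D=\{x\cdot e\ge y_0,\ 0\le t\le\vartheta(x\cdot e)\}.
\]
By \eqref{F1}, $\uh\le r-\rho'$ in $D$. Let $\gamma=(\tau,k)$ satisfy
\begin{equation}\label{large}
\tau\ge\sigma\big((k\cdot e)^+\big)+\vartheta(y_0)+R_{\rho'} .
\end{equation}
Every point $(t,x)\notin D$ with $t\ge0$ has $t\ge\vartheta(x\cdot e)-\vartheta(y_0)$. So \eqref{F2} gives $\uh^\gamma\ge r-\rho'$ outside $D$. Also $\uh=0$ on $D\cap\{t=0\}$. Hence $\uh^\gamma\ge\uh$ on $\partial D$, and then in $D$ by the maximum principle. Altogether $\uh^\gamma\ge\min\{\uh,r-\delta\}$ everywhere, and therefore
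\[
v^\gamma\ge\min\{v,r-\delta\}\qquad\text{for all }v\in\Omega .
\]
Let $v\in\Omega$ with $v\le r$ and $v\ne r$. Choose $t_0$ with $v(t_0,\cdot)\le r-\rho$ on $Q$. On the set $O=\{v>v^\gamma,\ t<t_0\}$ we have $r-\delta\le v^\gamma<v\le r$. By \eqref{past}, $O\subset\{x\cdot e\le c_0t+C\}$. Lemma \ref{lem:ancient}$(ii)$ shows that $O$ is empty. So $v^\gamma\ge v$ for $t<t_0$, and then for all $t$.

Consider the cone $\cC=\{(\tau,\xi):\tau>0,\ \xi\cdot e<c\tau\}$. By \eqref{speed}, condition \eqref{large} holds for all large elements of $G$ in any closed subcone of $\cC\cup\{0\}$. Lemma \ref{lem:fund} now gives $(i)$.

\paragraph{Step 3: the front.}
Put $\gamma_0=(\ell/c,k_0)$. We first note that
\begin{equation}\label{isfront}
\text{a nonstationary $v\in\Omega$ with $v\le r$ and $v^{\gamma_0}=v$ is a front of speed $c$.}
\end{equation}
Indeed, for $\gamma\in\Gamma_c$ and large $m$, part $(i)$ gives $v^\gamma=v^{\gamma+m\gamma_0}\ge v$. The same holds for $-\gamma$, so $v^\gamma=v$.

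By \eqref{speed}, $\bar\tau:=\limsup_j(\vartheta_{j+1}-\vartheta_j)\ge\ell/c$. Take a subsequence along which $\vartheta_{j+1}-\vartheta_j\to\bar\tau$ and $u_j\to W\in\cA$. By $(i)$,
\[
W(0,0)\le W(\ell/c,k_0)\le W(\bar\tau,k_0)=W(0,0).
\]
The ordered solutions $W^{\gamma_0}\ge W$ touch, so they are equal. By \eqref{isfront}, $W$ is an increasing front of speed $c$, and $W(+\infty)=r$.

\subsection{Convergence to this front along the level set}\label{sec:level}

We now prove that $\cA=\{W\}$. For $v\in\cA$ and $m\in\Z$, define $s_m$ and $v_{[m]}$ by
\[
v(s_m,mk_0)=r(0)-\rho,\qquad v_{[m]}=v^{(s_m,mk_0)}.
\]
Recall that $\partial_tv>0$. So, if $u_{j_n}\to v$, then $\vartheta_{j_n+m}-\vartheta_{j_n}\to s_m$ and $u_{j_n+m}\to v_{[m]}\in\cA$. Note also that $W_{[m]}=W$.

\begin{claim}\label{cl:criterion}
Let $v\in\cA$. If $v_{[-m]}\le W^C$ for some $C$ and all $m\ge1$, then $v=W$.
\end{claim}

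\begin{proof}
The hypothesis says that $v\le W^{C-s_{-m}-m\ell/c}$. Since $v(0,0)=W(0,0)$, it follows that $s_{-m}\le C-m\ell/c$. Hence $v^{-m\gamma_0}(C,0)\ge r(0)-\rho$.

By $(i)$, the sequence $v^{-m\gamma_0}$ decreases to some $W_*\in\Omega$. This limit is invariant under $\gamma_0$, and it satisfies $W_*\le v<r$ and $W_*(C,0)\ge r(0)-\rho$. By the choice of $\rho$ and \eqref{isfront}, $W_*$ is a front of speed $c$ with $W_*(+\infty)=r$. It lies below a time shift of $W$, so $W_*(-\infty)\le r'$. Lemma \ref{lem:halfspace}$(ii)$ forces $W_*(-\infty)=r'$. By Lemmas \ref{lem:growth} and \ref{lem:unique}, $W_*$ is a time shift of $W$.

So $v$ lies between two time shifts of $W$. Theorem \ref{th:liouville} and the equality $v(0,0)=W(0,0)$ give $v=W$.
\end{proof}

It remains to bound elements of $\cA$ from above by a fixed time shift of $W$. We will use the following consequence of $(i)$: for $v\in\cA$ and $t\le t_0$,
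\begin{equation}\label{back}
v(t,x)\le v(t_0,x+mk_0),\qquad m=\lfloor c(t_0-t)/\ell\rfloor .
\end{equation}

\begin{claim}\label{cl:positive}
If $r'>0$, then $\cA=\{W\}$.
\end{claim}

\begin{proof}
By Lemma \ref{lem:finite} there is a barrier $(E',\delta')$ at $r'$ of speed $c_0/2$, with exponent $\lambda'$ and $\delta'\le\rho/2$. Fix $t_0<0$ such that $W(t_0,\cdot)\le r'+\delta'/8$ on $Q$. Call a function $v$ \emph{good} if $v(t_0,\cdot)\le r'+\delta'/4$ on $Q$.

We first show that all good $v\in\cA$ lie below one time shift of $W$. By Lemma \ref{lem:tail} and \eqref{back}, there are $C'$ and $L'$, independent of $v$, such that
\[
v-r'\le C'e^{-\lambda'(x\cdot e-ct)}\le\delta'\qquad\text{on }\{t\le t_0,\ x\cdot e\ge ct+L'\}.
\]
Choose $C$ with $W^C\ge r-\delta$ on $\{x\cdot e\le ct+L'\}$. Since $r'+\delta'<r-\delta$, the set $\{v>W^C,\ t<t_0\}$ does not meet the hyperplane $x\cdot e=ct+L'$. In the part ahead of the hyperplane, both solutions are within $\delta'$ of $r'$, and
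\[
(v-W^C)/E'\le C'e^{\lambda'(c-c_0/2)t}.
\]
In the part behind it, both are within $\delta$ of $r$. The two cases of Lemma \ref{lem:ancient} show that both parts are empty. So $v\le W^C$ for $t<t_0$, and then for all $t$.

Next we show that $u_j$ is good for all large $j$. Otherwise, take $u_{j_n}\to W$, and let $i_n$ be the first index after $j_n$ such that $u_{i_n}$ is not good. Since $u_{j_n+m}\to W$ for each $m$, we have $i_n-j_n\to\infty$. Let $v$ be a limit point of $(u_{i_n})$. All the $v_{[-m]}$ with $m\ge1$ are good, so $v=W$ by Claim \ref{cl:criterion}. Then $u_{i_n}$ is good for some $n$, a contradiction.

So all elements of $\cA$ are good, and Claim \ref{cl:criterion} applies to each of them.
\end{proof}

When $r'=0$ there may be no barrier at $r'$ slower than $W$. This is the case for pulled fronts. We then show that $\uh$ is steeper than $W$ up to a bounded time shift. A curve does not separate space-time when $N\ge2$, but the Harnack inequality lets us thicken it into a moving hyperplane, which does.

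\begin{claim}\label{cl:steep}
If $r'=0$, there is $C$ such that, for all large $y$,
\[
\uh(\vartheta(y),x)\le W(y/c+C,x)\qquad\text{for }x\cdot e\ge y .
\]
\end{claim}

\begin{proof}
Let $t_1=\vartheta(y)$. Suppose that $\uh(t_1,x_1)>W(t_1-a,x_1)$ for some $a\in\R$ and some $x_1$ with $x_1\cdot e\ge y$. We must bound $t_1-a-y/c$ from above. No constant below depends on $y$, $x_1$ or $a$.

\medskip\noindent\emph{The curve.}
By Lemma \ref{lem:curve} there is a curve $\xi$ on $[0,t_1]$, ending at $x_1$, with $\uh(t,\xi(t))>W(t-a,\xi(t))$. Its graph ends in $D$. It starts outside $D$, because $\psi(\xi(0))>0$. Let $[t_2,t_1]$ be the maximal interval on which it stays in $D$, and put $y_2=\xi(t_2)\cdot e$. Either $y_2=y_0$ or $t_2=\vartheta(y_2)$. Since $\vartheta$ is strictly increasing on $[y_0,\infty)$, in both cases
\begin{equation}\label{exit}
y_2\le y,\qquad t_2\ge\vartheta(y_2)-\vartheta(y_0).
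\end{equation}
Since $\uh\le r-\rho'$ in $D$, the phase $t-a-\xi(t)\cdot e/c$ is at most some $C_1$ on $[t_2,t_1]$.

\medskip\noindent\emph{The moving hyperplane.}
Let $t\in[t_2,t_1]$ and $x\cdot e=\xi(t)\cdot e$. Choose $k\in\Z^N$ with $k\cdot e\ge0$ and $|x+k-\xi(t)|\le2\sqrt N$. Extended by $0$ to negative times, $\uh$ solves \eqref{E} in $\{x\cdot e>M\}$, and $\xi(t)\cdot e\ge M+4\sqrt N$. So the Harnack inequality gives a constant $\theta>0$ with
\[
\uh(t+1,x)\ge\uh(t+1,x+k)\ge\theta\,\uh(t,\xi(t))\ge\theta\,W(t-a,\xi(t)).
\]
By \eqref{growth} with $s_1=C_1$, and by \eqref{harnack}, $W(t-a-h,x)\le Ce^{-\beta h}W(t-a,\xi(t))$ for $h\ge0$. Hence there is $C_2\ge C_1$ such that, with $b=a+C_2$,
\begin{equation}\label{lateral}
\uh(t+1,x)\ge W(t-b,x)\qquad\text{for }t_2\le t\le t_1,\ x\cdot e=\xi(t)\cdot e .
\end{equation}
Put $z=c(t_2-b)$. The bound on the phase gives $z\le y_2$.

\medskip\noindent\emph{Comparison behind the hyperplane.}
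We apply Lemma \ref{lem:FM} to $w=W^{z/c}$, with the barrier $e^{\lambda z}E$ at $r$. On the set $S$ of that lemma, $x\cdot e-z-ct$ is bounded. Since $c>c_0/2$, the hypotheses hold with constants independent of $z$. Fix $\eps\le\eps_0$ with $\eps\max\varphi\le\delta/2$, where $\varphi$ is the periodic factor of $E$. Let
\[
\underline u(t,x)=(w-\eps F)(\varrho_-(t-t_2),x)\le W(t-b,x).
\]
We have $F(0,x)\ge1$ when $x\cdot e-z$ is below some constant, while $w(0,x)$ stays away from $r$ for the other $x$. So $\underline u(t_2,\cdot)\le r-\eps_1$ for a constant $\eps_1\in(0,\delta/2]$.

Let $C_3=1+\vartheta(y_0)+R_{\eps_1}$ and $\overline u(t,x)=\uh(t+C_3,x)$. By \eqref{F2}, \eqref{exit} and the Lipschitz bound on $\vartheta$,
\begin{equation}\label{plateau}
\overline u\ge r-\eps_1\qquad\text{on }\{t\ge t_2,\ x\cdot e\le y_2+c_0(t-t_2)\}.
\end{equation}
We compare $\underline u$ and $\overline u$ in the region $\{t_2\le t\le t_1,\ x\cdot e\le\xi(t)\cdot e\}$. On its parabolic boundary $\underline u\le\overline u$, by \eqref{lateral} and \eqref{plateau}. Where $\eps F(\varrho_-(t-t_2),x)>\delta/2$, we have $x\cdot e\le z+c_0(t-t_2)/2$, and so $\underline u<r-\delta/2\le\overline u$ by \eqref{plateau}. Everywhere else $\underline u$ is a subsolution. The maximum principle gives $\underline u\le\overline u$ in the whole region.

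\medskip\noindent\emph{Conclusion.}
The region contains the point $(t_1,ye)$. Let
\[
\Phi=t_1-b-y/c=t_1-t_2+(z-y)/c\le t_1-t_2 .
\]
By \eqref{exit}, $y-z\ge y-y_2\ge c_0(t_1-t_2-\vartheta(y_0))$. Hence $y-z-c_0(t_1-t_2)/2\ge c_0\Phi/2-C$. For $y\ge\bar y_{C_3}$, estimate \eqref{F1} yields
\[
\widetilde W(\Phi-1,ye)-Ce^{-\lambda c_0\Phi/2}\le\underline u(t_1,ye)\le\overline u(t_1,ye)\le r(ye)-\rho_{C_3}.
\]
As $\widetilde W(s,\cdot)\to r$ uniformly when $s\to+\infty$, the number $\Phi$ is bounded above. So is $t_1-a-y/c=\Phi+C_2$.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{prop:step}]
Suppose that $r'=0$, and let $v\in\cA$. Claim \ref{cl:steep} with $y=j\ell$ gives $v(0,x)\le W(C,x)$ for $x\cdot e\ge0$. By \eqref{back},
\[
v\le W^{C'}\qquad\text{on }\{t\le0,\ x\cdot e\ge ct+\ell\}
\]
for any $C'\ge C+\ell/c$. Choose $C'$, independent of $v$, such that also $W^{C'}\ge r-\delta$ on $\{x\cdot e\le ct+\ell\}$. Lemma \ref{lem:ancient}$(ii)$ gives $v\le W^{C'}$ for $t<0$, and then for all $t$. By Claim \ref{cl:criterion}, $\cA=\{W\}$.

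With Claim \ref{cl:positive}, we now know in all cases that $u_j\to W$ and $\vartheta_{j+1}-\vartheta_j\to\ell/c$. For large $t$ let $Y(t)=\vartheta^{-1}(t)$, so that $Y(t)/t\to c$. The three cases in $(ii)$ are those where $t_n-\vartheta(k_n\cdot e)$ tends to $+\infty$, is bounded, or tends to $-\infty$. In the first case $v\ge r$ by \eqref{F2}. For the other two we use \eqref{cells}, which holds for all $\bar x\in\R^N$. In the second case it places $v$ between two time shifts of $W$, and Theorem \ref{th:liouville} applies. In the third it gives $v\le W^a$ for every $a$, so $v\le r'$.
\end{proof}

\subsection{Construction and minimality of the terrace}

We prove Theorem \ref{th:exist}. Starting from $p_0=p$, apply Proposition \ref{prop:step} with $r=p_{i-1}$. Call $U_i$, $c_i$, $Y_i$ and $p_i$ the resulting $W$, $c$, $Y$ and $r'$. Since $\Sigma$ is finite, we reach $p_J=0$ for some $J$.

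Part $(i)$ at step $i$, applied to $v=U_{i+1}$ and $(\tau,k)=(\ell/c_i,k_0)$, gives $\ell/c_i-\ell/c_{i+1}\ge0$. So $c_i\le c_{i+1}$, and we have a terrace with increasing fronts. By part $(ii)$,
\begin{equation}\label{Omega}
\Omega=\{p_0,\dots,p_J\}\cup\{U_i^a:\ 1\le i\le J,\ a\in\R\}.
\end{equation}
If $k_n\cdot e-Y_i(t_n)$ is bounded, the limit points of $\uh^{(t_n,k_n)}$ are strictly above $p_i$. Part $(ii)$ at step $i+1$ therefore shows that
\begin{equation}\label{gaps}
Y_{i+1}(t)-Y_i(t)\to+\infty .
\end{equation}

\paragraph{Stability from below.}
Let $r=p_{i-1}$, and let $(E,\delta)$ be the barrier at $r$ fixed in Section \ref{sec:front}. Let $h$ be an entire solution with $r-\delta\le h\le r$ for $t\le0$. For every $a$, the set $\{U_i^a>h,\ t<0\}$ lies in some half-space $\{x\cdot e\le c_it+C\}$. It is empty by Lemma \ref{lem:ancient}$(ii)$. Letting $a\to+\infty$ gives $h=r$.

Now consider the solution starting from $r-\eps$, which is periodic in $x$. For small $\eps$ it stays above $r-\delta$. Otherwise its first exit time would tend to infinity along a sequence $\eps\to0$, and shifting by this time would produce in the limit a solution $h\ne r$ as above. All its limit orbits are then equal to $r$, so it converges uniformly to $r$.

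\paragraph{Minimality.}
The main point is the following.

\begin{claim}\label{cl:slow}
If $V$ is a front of speed $c'<c_i$ and $V(+\infty)\ge p_{i-1}$, then $V(-\infty)\ge p_{i-1}$.
\end{claim}

\begin{proof}
We use the notation of Section \ref{sec:front} for $r=p_{i-1}$. By \eqref{speed}, there is $R\ge0$ with $\sigma(h)\le h/c'+R$ for all $h\ge0$, and $j\ell-c'\vartheta_j\to+\infty$. So for large $j$, \eqref{F1} gives $u_j\le r-\rho_R$ in
\[
H_j=\{-\vartheta_j\le t\le0,\ x\cdot e\ge c't\},
\]
and $u_j=0$ on $H_j\cap\{t=-\vartheta_j\}$. Take a barrier $(E',\delta')$ at $r$ of speed $c'/2$, with $\delta'\le\rho_R$. Choose $a$ such that $V^a\ge r-\delta'$ on $\{x\cdot e\le c't\}$. The maximum principle gives $u_j\le V^a$ in $H_j$. Hence $U_i\le V^a$ on $\{t\le0,\ x\cdot e\ge c't\}$.

By Lemma \ref{lem:ancient}$(ii)$, $U_i\le V^a$ for $t<0$, and then everywhere. Fix $c''\in(c',c_i)$. Evaluating at $(j\ell/c'',x+jk_0)$ and letting $j\to\infty$, we get $r\le V(-\infty)$.
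\end{proof}

Let $V$ be a front of speed $c'$ with $V(+\infty)=p_{i-1}$. Let $m\ge i$ be the smallest index such that $p_m\le V(-\infty)$. Claim \ref{cl:slow} at step $m$ shows that $c'\ge c_m\ge c_i$.

Suppose that $c'=c_i$. Then $V$, $U_i$ and $U_m$ have the same speed. Lemma \ref{lem:halfspace}$(ii)$ with $(V_1,V_2)=(U_m,V)$, together with the choice of $m$, gives $V(-\infty)=p_m$. The same lemma with $(V_1,V_2)=(V,U_i)$ gives $m=i$. By Lemmas \ref{lem:growth} and \ref{lem:unique}, $V$ is a time shift of $U_i$. So the terrace is minimal, and Theorem \ref{th:exist} is proved. \qed

\subsection{Uniform convergence for front-like data}

We prove Theorem \ref{th:conv} and Remark \ref{rem:tails}. Define $m_i(t)=t-Y_i(t)/c_i$. Then $m_i(t)=o(t)$, and \eqref{separation} is \eqref{gaps}. Let $u$ be a solution whose datum is front-like, or is as in Remark \ref{rem:tails}.

\begin{lemma}\label{lem:sandwich}
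There is $C$ with the following property. If $t_n\to+\infty$, $u^{(t_n,k_n)}\to v$ and $\uh^{(t_n,k_n)}\to\widehat v$, then $\widehat v^{\,-C}\le v\le\widehat v^{\,C}$.
\end{lemma}

\begin{proof}
The datum $u_0$ lies above a lattice translate of the one in Assumption \ref{ass}. As in Lemma \ref{lem:uhat}, $u(t,\cdot)\to p$ uniformly on each half-space $\{x\cdot e\le y\}$. Hence $u(C,\cdot)\ge\psi$ for some $C$, which gives the lower bound.

For the upper bound, take a barrier $(E_1,\delta)$ at $p$ of speed $c_0/2$. In cases $(a)$ and $(b)$ of Remark \ref{rem:tails}, take also a barrier $(E_2,\delta)$ at $0$ with exponents satisfying $\kappa_0(\lambda)<\mu<c_J\lambda$, where $\lambda=0$ in case $(b)$. Under \eqref{frontlike}, put $E_2=0$. We choose $\delta$ smaller than $\min(p-p_1)$ and $\min p_{J-1}$. For a large $t_0$, let
\[
w(t,x)=\uh(t+t_0,x),\qquad F=\chi(w-p)E_1+\chi(w)E_2 .
\]
We check the hypotheses of Lemma \ref{lem:FM}. No $p_i$ takes values in the ranges $[p-\delta/2,p-\delta/4]$ and $[\delta/4,\delta/2]$. So, by \eqref{Omega} and compactness, $\partial_tw$ has a positive lower bound where $w$ lies in these ranges, if $t_0$ is large. On $\{w\le p-\delta/4\}$ we have $x\cdot e\ge3c_0t/4$ by Lemma \ref{lem:uhat}$(iii)$, so $E_1$ decays exponentially in time there. On $\{w\le\delta/2\}$, estimate \eqref{F2} for $r=p_{J-1}$ gives $x\cdot e\ge c't-C$, for any fixed $c'\in(0,c_J)$. So $E_2$ decays exponentially in time on this whole set.

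Fix $\eps\le\eps_0$ so small that $\eps\chi(w)E_2\le\delta/2$, and let $\overline u(t,x)=(w+\eps F)(\varrho_+(t),x)$. Where $\eps F>\delta/2$ we have $\overline u>p$. Elsewhere $\overline u$ is a supersolution.

There is $R$ such that $\overline u(0,\cdot)\ge p$ on $\{x\cdot e\le-R\}$. If $E_2\ne0$, then on $\{x\cdot e\ge-R\}$ we also have
\[
\overline u(0,x)\ge\min\{\delta/4,\ \eps e^{-\lambda x\cdot e}\}\ge\eta_1e^{-\lambda x\cdot e}
\]
for some $\eta_1>0$ independent of $u_0$. In case $(b)$, ``small enough'' means less than $\eta_1$. In all cases $u_0(\cdot+jk_0)\le\overline u(0,\cdot)$ for some large $j$. Comparison gives
\[
u(t,x+jk_0)\le\uh(t+t_0+1,x)+\eps F(\varrho_+(t),x).
\]
If $\widehat v=p$, the upper bound is trivial. Otherwise $k_n\cdot e\ge2c_0t_n/3$ for large $n$, and the last term tends to $0$ near $(t_n,k_n)$. We obtain
\[
v(t,x)\le\widehat v(t+t_0+1,x-jk_0)\le\widehat v(t+t_0+1+jT,x).\qedhere
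\]
\end{proof}

By Lemma \ref{lem:sandwich} and Theorem \ref{th:liouville}, $v=p_i$ whenever $\widehat v=p_i$, and $v$ is a time shift of $U_i$ whenever $\widehat v$ is. With \eqref{Omega}, this proves part $(i)$ of Theorem \ref{th:conv}. It also shows that Proposition \ref{prop:step}$(ii)$ holds at each step with $u$ in place of $\uh$.

For part $(ii)$, let $k=k_i(t,x')$ be a lattice point nearest to $x'+Y_i(t)e$. As $t\to+\infty$, with $x'$ arbitrary, all limit points of $u^{(t,k)}$ are time shifts of $U_i$. So for large $t$ the value $u(t,k)$ stays in a compact subset of $(p_i(0),p_{i-1}(0))$. The relation
\[
u(t,k)=U_i\big(Y_i(t)/c_i+\zeta_i(t,x'),\,k\big)
\]
therefore defines a bounded function $\zeta_i$. Moreover, along any sequence,
\begin{equation}\label{shift}
u^{(t,k)}\to U_i^a\quad\Longrightarrow\quad\zeta_i(t,x')+\frac{Y_i(t)-k\cdot e}{c_i}\to a .
\end{equation}

Take any $t_n\to+\infty$ and $x_n\in\R^N$. After extraction, each $x_n\cdot e-Y_i(t_n)$ has a limit in $[-\infty,+\infty]$. By \eqref{gaps}, at most one of these limits is finite. If the $i$-th one is, then $x_n-k_i(t_n,x_n')$ is bounded. By \eqref{shift}, both $u(t_n,x_n)$ and the sum in $(ii)$ are then equal to
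\[
U_i\big(t_n-m_i(t_n)+\zeta_i(t_n,x_n'),x_n\big)+o(1).
\]
Otherwise there is $i\in\{0,\dots,J\}$ such that the limits are $+\infty$ up to the index $i$ and $-\infty$ after it. Then both quantities equal $p_i(x_n)+o(1)$. This proves $(ii)$.

For part $(iii)$, we have $u(t,\cdot+k)\le u(t,\cdot)$ whenever $k\cdot e\ge0$. Since $\partial_tU_i$ is bounded, it is enough to show that $\zeta_i(t_n,x_n')-\zeta_i(t_n,0)\to0$ for any $t_n\to+\infty$ and any $x_n'$. Let $k_n=k_i(t_n,0)$ and $k_n'=k_i(t_n,x_n')$. After extraction,
\[
u^{(t_n,k_n)}\to U_i^a,\qquad u^{(t_n,k_n')}\to U_i^{a'},\qquad(k_n'-k_n)\cdot e\to h\in\R .
\]
The subgroup $\{k\cdot e:k\in\Z^N\}$ of $\R$ is either discrete or dense. In both cases there are $l_\pm\in\Z^N$, with $l_\pm\cdot e$ arbitrarily close to $h$, such that $l_-\cdot e\le(k_n'-k_n)\cdot e\le l_+\cdot e$ for large $n$. Then
\[
u^{(t_n,k_n+l_+)}\le u^{(t_n,k_n')}\le u^{(t_n,k_n+l_-)} .
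\]
In the limit, $a-l_+\cdot e/c_i\le a'\le a-l_-\cdot e/c_i$. Hence $a'=a-h/c_i$, and \eqref{shift} gives $\zeta_i(t_n,x_n')-\zeta_i(t_n,0)\to0$. The proof of Theorem \ref{th:conv} is complete. \qed

\end{document}
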